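\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rad}{\operatorname{rad}}
\newcommand{\cond}{\operatorname{cond}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title[Smooth concentration for shifted equal totients]
{Smooth Concentration for Shifted Equal Values of Euler's Totient Function}
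\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Put
\[
 S_h(x)=\#\{n\le x:\varphi(n)=\varphi(n+h)\},\qquad
 L=\exp\left(\frac{\log x\,\log_3x}{\log_2x}\right).
\]
We show that
\[
 S_1(x)\le xL^{-13/8+o(1)}.
\]
The previous bound, due to Li, was
$x\exp\{-(\frac12-o(1))\sqrt{\log x\,\log_2x}\}$.  Once the
Graham--Holt--Pomerance family is removed, the exponent $13/8$ holds
uniformly for $h\le\sqrt x$, the exponent $3/2$ holds uniformly for all $h$,
and the exponent $2$ holds on average over $h\le x^\kappa$ for any fixed
$\kappa>0$.  The last exponent is optimal if Pomerance's conjecture on
popular values of $\varphi$ is true.  The main step shows, with a power
saving, that the common totient of an off-diagonal solution is composed
almost entirely of primes below $(\log x)^{1+\eps}$.
\end{abstract}

\maketitle

\section{Introduction}

We write $\log_k$ for the $k$th iterate of the logarithm, $P^+(m)$ for the
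greatest prime dividing $m$ (with $P^+(1)=1$), and $\rad(m)$ for the product
of the primes dividing $m$.  Throughout,
\[
 S_h(x)=\#\{n\le x:\varphi(n)=\varphi(n+h)\},\qquad
 \lambda=\frac{\log_3x}{\log_2x},\qquad L=L(x)=x^\lambda .
\]
Erd\H os--Pomerance--S\'ark\"ozy \cite{EPS} showed that
$S_1(x)\ll x\exp\{-(\log x)^{1/3}\}$ and conjectured that
$S_1(x)=x^{1-o(1)}$.  Graham--Holt--Pomerance \cite{GHP} extended the upper
bound to each fixed $h$ after removing an explicit family of solutions, and
Pollack--Pomerance--Trevi\~no \cite{PPT} made this uniform in $h$.  Yamada
\cite{Yamada} replaced the cube root by a square root.  The best earlier
bound that we know of is Li's \cite{Li}:
\[
 S_1(x)\ll x\exp\{-(\tfrac12-o(1))\sqrt{\log x\,\log_2x}\}.
\]

The family to be removed is the following.  Call $n$ \emph{diagonal} for the
shift $h$ if
\begin{equation}\label{eq:diagonal}
 n=jp,\qquad n+h=(j+h)q,\qquad \rad(j)=\rad(j+h),
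\end{equation}
where $p$ and $q$ are primes not dividing $j$.  Then $j(p-1)=(j+h)(q-1)$, so
that
\begin{equation}\label{eq:GHP}
 p=\frac{j+h}{(j,h)}\,r+1,\qquad q=\frac{j}{(j,h)}\,r+1
\end{equation}
for an integer $r\ge1$.  This is the parametrization of \cite{GHP}, and every
diagonal $n$ satisfies $\varphi(n)=\varphi(n+h)$.  Let $D_h(x)$ count the
diagonal $n\le x$, and put
\[
 E_h(x)=S_h(x)-D_h(x)\ge0.
\]
By parity, $D_h(x)=0$ when $h$ is odd.  The table lists the known savings,
where a saving $s$ means an error term $O(xe^{-s})$.
\begin{center}
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}lll@{}}
\toprule
Reference & shifts & saving\\
\midrule
\cite{EPS,GHP,PPT} & $h\le\exp\{(\log x)^{1/3}\}$ & $(\log x)^{1/3}$\\
Yamada \cite{Yamada} & fixed $h$ & $(2^{-1/2}+o(1))\sqrt{\log x\,\log_3x}$\\
Li \cite{Li} & $h\le\exp\{(\log x)^{1/2-o(1)}\}$
 & $(\frac12+o(1))\sqrt{\log x\,\log_2x}$\\
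Theorem~\ref{thm:main} & all $h$ & $(\frac32+o(1))\log x\,\log_3x/\log_2x$\\
Theorem~\ref{thm:main} & $h\le\sqrt x$
 & $(\frac{13}8+o(1))\log x\,\log_3x/\log_2x$\\
Theorem~\ref{thm:mean} & mean over $h\le x^\kappa$
 & $(2+o(1))\log x\,\log_3x/\log_2x$\\
\bottomrule
\end{tabular}
\end{center}

\begin{theorem}[Diagonal decomposition on the scale $L$]\label{thm:main}
Fix $\theta\in[\frac12,\frac58]$.  As $x\to\infty$, uniformly for
$1\le h\le x^{3-4\theta}$,
\[
 S_h(x)=D_h(x)+O\bigl(xL^{-1-\theta+o(1)}\bigr).
\]
For $\theta=\frac12$ the estimate is uniform in all $h\ge1$.
\end{theorem}

This contains both decompositions of \cite{Li}; see Remark~\ref{rem:cutoff}.
The choice $\theta=\frac58$ gives the following.

\begin{corollary}[Odd shifts]
Uniformly for odd $h\le\sqrt x$, and in particular for $h=1$,
\[
 \#\{n\le x:\varphi(n)=\varphi(n+h)\}
 \le x\exp\left\{-\left(\frac{13}8-o(1)\right)
       \frac{\log x\,\log_3x}{\log_2x}\right\}.
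\]
\end{corollary}

\begin{theorem}[Mean value over the shift]\label{thm:mean}
Fix $\kappa>0$.  As $x\to\infty$, uniformly for $H\ge x^\kappa$,
\[
 \frac1H\sum_{h\le H}E_h(x)\le xL^{-2+o(1)}.
\]
In particular, $E_h(x)\le xL^{-2+o(1)}$ for all but $o(H)$ shifts $h\le H$.
\end{theorem}

Section~\ref{sec:further} shows that equality holds in this mean value for
$x^\kappa\le H\le x$ if Pomerance's conjecture on popular values of $\varphi$
is true.  In that case $L$ is the correct scale in Theorem~\ref{thm:main}, and
the exponent there cannot exceed $2$.  We expect the exponent $2$ for every
individual shift, but we do not prove this.

\subsection{Plan of the proof and sources of the ideas}
We first show that, apart from $O(x^{1-c})$ off-diagonal solutions, both $n$
and $n+h$ lie in a set $\cA$ of density about $L^{-1}$ whose members factor
flexibly.  Membership of $n$ saves $L$.  Membership of a divisor
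$q\approx x^\theta$ of $n+h$ saves a further $L^\theta$, provided that $\cA$
is well distributed to such moduli.

The closest relative of the first step is Pollack's recent paper
\cite{Pollack}, which gives the bound $xL^{-1/2+o(1)}$ for amicable numbers
by a proof that it attributes to ChatGPT Astra.  The Rankin argument of
Lemma~\ref{lem:census} and the set partitions of Lemma~\ref{lem:rough} have
counterparts there, and earlier ones in \cite{Pom80,BFPS} and \cite{Li}
respectively.  Very large prime factors are treated in the manner of
\cite{EPS,GHP,Pom15,Pollack}.

The second step is modelled on the bound of de la Bret\`eche--Drappeau
\cite{BD} for consecutive smooth numbers.  It uses the dispersion method as
in Fouvry--Tenenbaum \cite{FT}, with Drappeau's separation of small
conductors \cite{Drappeau}.  The level $5/8$ for triple convolutions is due
to Pascadi \cite[Proposition~6.3]{Pascadi}, for residues up to a small power
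of $x$; see Jain \cite{Jain} for a version with more uniformity in the
residue.  We claim no new level of distribution.  We prove the form needed
here, with $h\le x^{3-4\theta}$, from the counting theorem stated next.

\subsection{The spectral input}
For $g=(g_{ij})\in\SL_2(\R)$, $\rho>0$ and $Y\ge1$, put
\[
 \|g\|_\rho=\max\bigl(|g_{11}|,\,|g_{12}|/\rho,\,\rho|g_{21}|,\,|g_{22}|\bigr),
 \qquad
 k_{Y,\rho}(g)=\frac{\one\{\|g\|_\rho\le3Y\}}{\|g\|_\rho}.
\]
Note that $\|g\|_\rho\ge2^{-1/2}$.

\begin{theorem}[Grimmelt--Merikoski]\label{thm:GM}
Let $\Gamma\subseteq\SL_2(\Z)$ be a congruence subgroup, and let
$\cN\subset\SL_2(\R)$ be a finite union of cosets $\Gamma g$.  Let
$A_0,C_0,D_0>0$ with $A_0D_0\ge2$, and let $Z\ge1$.  Suppose that
$F(g)=f(g_{11}/A_0,g_{21}/C_0,g_{22}/D_0)$, where $f$ is smooth, is supported
where all three variables have absolute value in $[1,2]$, and has its partial
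derivatives of each order $0\le i\le10$ bounded by $Z^i$.  If
$X_0,X_1,X_2\ge1$ and $X_0X_1X_2\ge A_0D_0$, then, uniformly in $\Gamma$ and
$\cN$,
\[
 \sum_{g\in\cN}F(g)
 -\frac{|\Gamma\backslash\cN|}{\vol(\Gamma\backslash\SL_2(\R))}\int F(g)\,dg
 \ll Z^{O(1)}(A_0D_0)^{1/2+o(1)}X_0^{1/4}(\cK_1\cK_2)^{1/2},
\]
where $dg$ is Haar measure and
\[
 \cK_1=\sum_{g\in\Gamma}k_{X_1,A_0/C_0}(g),\qquad
 \cK_2=\sum_{g\in\Gamma\backslash\cN}\ \sum_{g'\in\cN}
        k_{X_2,D_0/C_0}(g^{-1}g').
\]
\end{theorem}

This is \cite[Theorem~1.1]{GM} for the trivial character, with the point mass
at the identity and the counting measure on representatives of
$\Gamma\backslash\cN$ as the two weights.  We have inserted Selberg's
eigenvalue bound and dropped the nonnegative main terms that are subtracted
from the two kernels there.  Theorem~\ref{thm:GM} is needed only for
$\theta>\frac12$ in Theorem~\ref{thm:main}.

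\subsection{The power-saving transfer}
Let $m_{>y}$ be the largest divisor of $m$ composed of primes exceeding $y$.
For fixed $0<\eps\le1/100$, define
\[
 y=(\log x)^{1+\eps},\qquad
 \cA=\{m\le x:\ \varphi(m)_{>y}\le x^\eps,\ P^+(m)\le x^{3\eps}\}.
\]
Let $\cE_h(x)$ be the set of solutions $n$ of $\varphi(n)=\varphi(n+h)$ that
satisfy $n+h\le x$ and are not diagonal.

\begin{theorem}[Smooth concentration]\label{thm:transfer}
Uniformly in $h\ge1$, all but $O_\eps(x^{1-\eps^2/7000})$ of the integers
$n\in\cE_h(x)$ satisfy $n\in\cA$ and $n+h\in\cA$.
\end{theorem}

\section{Preliminaries}

We take $x$ large.  Implied constants and $o(1)$ terms may depend on
$\eps,\kappa,\theta$, but never on $h$.  The constant in an exponent $O(\eps)$
is absolute.  The notation $m\sim N$ means $N<m\le2N$.  For $m\le x^{O(1)}$ we
use freely that $\tau(m)$, $m/\varphi(m)$ and $\sigma(m)/m$ are $L^{o(1)}$.

If $n\le x$ and $\varphi(n+h)=\varphi(n)$, then $n+h\le x\log x$.  Hence
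$E_h(x)\le\#\cE_h(x\log x)$.  Since $L(x\log x)=L(x)^{1+o(1)}$, it suffices to
prove Theorems~\ref{thm:main} and~\ref{thm:mean} with $\#\cE_h(x)$ in place of
$E_h(x)$.  In particular we may assume that $h<x$.

The set $\cA$ contains all divisors of its members.  Multiplying prime factors
one at a time shows that
\begin{equation}\label{eq:greedy}
 \text{every $m\in\cA$ with $m>N\ge1$ has a divisor in $(N,Nx^{3\eps}]$.}
\end{equation}
If $\phi\in C_c^1(\R)$ has integral zero, comparison of a Riemann sum with the
integral gives
\begin{equation}\label{eq:meanzero}
 \Bigl|\sum_{i\in\Z}\phi(a+bi)\Bigr|\le\int_\R|\phi'|\qquad(a\in\R,\ b>0).
\end{equation}

\begin{lemma}[The size of $\cA$]\label{lem:census}
For $N\ge1$,
\begin{equation}\label{eq:census}
 \#\{m\in\cA:m\le N\}\le N^{1-\lambda}L^{4\eps}.
\end{equation}
If $N\ge x^{4\eps}$, $1\le e\le x^\eps$ and $(b,e)=1$, then
\begin{equation}\label{eq:censusAP}
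 \#\{m\in\cA:m\sim N,\ m\equiv b\ (\mathrm{mod}\ e)\}
 \ll e^{-1}N^{1-\lambda}L^{9\eps}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\lambda_1=(1-\eps)\lambda$.  Let $g$ be completely multiplicative, with
$g(p)=p^{\lambda_1}$ for $p\le y$ and $g(p)=p^{-\lambda_1}$ for $p>y$.  Since
$y^{\lambda_1}=(\log_2x)^{1-\eps^2}$,
\[
 \sum_{v\ge1}\frac{g(v)}v
 \le\zeta(1+\lambda_1)\exp\{O(y^{\lambda_1}\log_2y)\}=(\log x)^{o(1)}.
\]
Consequently
\[
 \sum_{m\le x}\frac{g(\varphi(m))}m
 \le\prod_{p\le x}\left(1+\frac{g(p-1)}{p(1-p^{\lambda_1-1})}\right)
 \le\exp\{(\log x)^{o(1)}\}=L^{o(1)}.
\]
For $m\in\cA$ we have
$g(\varphi(m))\ge\varphi(m)^{\lambda_1}x^{-2\eps\lambda_1}
\gg m^{\lambda_1}L^{-2\eps}$.  Thus, for $N\le x$, the count in
\eqref{eq:census} is at most
\[
 N^{1-\lambda_1}\sum_{m\in\cA}m^{\lambda_1-1}\le N^{1-\lambda}L^{3\eps+o(1)}.
\]
The range $N>x$ follows by monotonicity.

For \eqref{eq:censusAP}, use \eqref{eq:greedy} to write $m=m_1m_2$ with
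$x^\eps<m_1\le x^{4\eps}$.  Then $m_2\in\cA$, $m_2>Nx^{-4\eps}$ and
$2N/m_2\ge e$.  Given $m_2$, the congruence leaves $O(N/(em_2))$ values of
$m_1$.  By \eqref{eq:census}, the sum of $1/m_2$ is
$\ll(Nx^{-4\eps})^{-\lambda}L^{4\eps}\log x\ll N^{-\lambda}L^{9\eps}$.
\end{proof}

\begin{lemma}[Common rough divisors of two totients]\label{lem:rough}
Let $\mathfrak m(d)$ be the sum of $1/a$ over the squarefree $a\le x$ with
$d\mid\varphi(a)$.  Uniformly for $D\ge1$,
\[
 \sum_{\substack{d>D\\ d=d_{>y}}}\mathfrak m(d)^2\le D^{-\eps/4}x^{o(1)}.
\]
\end{lemma}

\begin{proof}
Only $d\le x$ contribute.  Write $d=p_1\cdots p_k$ with primes $p_i>y$, so
that $k\le\log x/\log y$, and put $z=1+\log x$.  Suppose that $d$ divides
$\prod_{p\mid a}(p-1)$.  Then there is a partition $\pi$ of $\{1,\dots,k\}$,
and there are distinct primes $q_I\mid a$ for $I\in\pi$, such that
$\prod_{i\in I}p_i$ divides $q_I-1$.  The primes $q\le x$ with $e\mid q-1$
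have reciprocal sum at most $z/e$.  Hence
\[
 \mathfrak m(d)\le\frac zd\sum_\pi z^{|\pi|}
 \le\frac zd(z+k)^k\le\frac zd(2\log x)^k.
\]
The middle inequality follows by inserting the indices one at a time: each
either starts a block or joins one of fewer than $k$ blocks.  The sum in the
lemma is therefore at most
\[
 z^2D^{-\eps/4}\prod_{p>y}\left(1-\frac{4(\log x)^2}{p^{2-\eps/4}}\right)^{-1}.
\]
Each subtracted term is $o(1)$, and their sum is
$\ll(\log x)^2y^{-1+\eps/4}\le(\log x)^{1-\eps/2}$.
\end{proof}

For a finitely supported arithmetic function $f$, put
$\widehat f(\chi)=\sum_df(d)\chi(d)$.  For $(b,q)=1$, define
\[
 f(b;q)=\sum_{d\equiv b\ (q)}f(d),\qquad
 f^\sharp(b;q)=\frac1{\varphi(q)}
   \sum_{\substack{\chi\bmod q\\ \cond\chi\le x^\eps}}
   \overline\chi(b)\widehat f(\chi),\qquad
 f^\flat(b;q)=f(b;q)-f^\sharp(b;q).
\]

\begin{lemma}[Large conductors]\label{lem:sieve}
If $f$ is supported on $[1,D]$ and $Q\le x^2$, then
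\[
 \sum_{q\le Q}\ \sum_{\substack{b\bmod q\\(b,q)=1}}|f^\flat(b;q)|^2
 =\sum_{q\le Q}\frac1{\varphi(q)}
   \sum_{\substack{\chi\bmod q\\ \cond\chi>x^\eps}}|\widehat f(\chi)|^2
 \ll(\log x)^2(Q+Dx^{-\eps})\sum_d|f(d)|^2.
\]
\end{lemma}

\begin{proof}
The equality is orthogonality.  Write $q=ek$ with $e=\cond\chi$, and use
$\varphi(q)\ge\varphi(e)\varphi(k)$.  Apply the large sieve
\cite[Theorem~7.13]{IK} to $f(d)\one\{(d,k)=1\}$.  It bounds the terms with
given $k$ and $e\sim E$ by $O(\varphi(k)^{-1}(E+D/E)\sum|f(d)|^2)$.  Now sum
over $k\le Q$ and over dyadic $E\in[x^\eps,Q]$.
\end{proof}

\section{Proof of the transfer theorem}

We use twice the fact that $\varphi(m)/m$ determines $\rad(m)$.  Indeed, for
$m>1$ the prime $P^+(m)$ is the largest prime in the reduced denominator of
$\varphi(m)/m$, and one may remove its Euler factor and repeat.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
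Put $\delta=\eps^2/6400$.  Discard $n$ if $n\le x^{1-\delta}$, if
$(n,h)>x^\delta$, or if $n$ or $n+h$ is divisible by the square of an integer
exceeding $x^\delta$.  This removes at most $x^{1-\delta+o(1)}$ values.  For
the remaining $n$ and for $N\in\{n,n+h\}$, we have $N/\rad(N)\le x^{2\delta}$,
and no prime exceeding $x^\delta$ divides $N$ twice.  Let
$M=\varphi(n)=\varphi(n+h)$.  Each case below excludes the earlier ones.

\medskip\noindent\emph{Two large primes.}
Suppose that $p=P^+(n)$ and $q=P^+(n+h)$ satisfy $pq>x^{1+\delta}$.  Both
exceed $x^\delta$.  Writing $n=ap$ and $n+h=bq$, we have $ab<x^{1-\delta}$ and
\[
 \varphi(a)(p-1)=\varphi(b)(q-1),\qquad b(q-1)-a(p-1)=h+a-b.
\]
If $\varphi(a)/a=\varphi(b)/b$, then $\rad(a)=\rad(b)$, and the two equations
give $b=a+h$.  This makes $n$ diagonal, which is excluded.  So the linear
system in $p-1$ and $q-1$ is nonsingular, and the pair $a,b$ determines $n$.
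This case contributes $O(x^{1-\delta}\log x)$.

\medskip\noindent\emph{One very large prime.}
Suppose that one of the two integers is $N=ap$ with a prime $p>x^{9/10}$.
Write the other as $N'=N+h'$, where $h'=\pm h$.  Then
$P^+(N')\le x^{1/10+\delta}\le x^{1/9}$, so $N'$ has a divisor
$b\in(x^{1/3},x^{4/9}]$.  Since $aM=\varphi(a)(N-a)$,
\begin{equation}\label{eq:twocong}
 aM\equiv0\pmod{\varphi(b)},\qquad aM\equiv-\varphi(a)(a+h')\pmod b.
\end{equation}
Thus $e=(b,\varphi(b))$ divides $\varphi(a)(a+h')$.  This integer is nonzero.
Otherwise $N'=a(p-1)$ and $\varphi(N')/N'=\varphi(a)/a$, which gives
$\rad(N')\le a<x^{1/10}$, whereas $\rad(N')\ge x^{1-3\delta}$.  So $a$ and
$h'$ leave $x^{o(1)}$ choices of $e$.

Given $a,h',b$, the congruences \eqref{eq:twocong} place $aM\le x^{11/10}$ in
one class modulo $b\varphi(b)/e\le x^{8/9}$, and $aM$ then determines $p$.
Since $\sum_{b>x^{1/3},\,e\mid b}e/b^2\le2x^{-1/3}$, this case contributes at
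most
\[
 \sum_{h'=\pm h}\ \sum_{a\le x^{1/10}}\ \sum_e\
 \sum_{\substack{x^{1/3}<b\le x^{4/9}\\e\mid b}}
 \frac{2x^{11/10}e}{b\varphi(b)}\le x^{13/15+o(1)}.
\]

\medskip\noindent\emph{A large rough part.}
Suppose that $M_{>y}>x^\eps$.  Start with the list of primes dividing $n$, and
repeatedly merge two entries whose product is at most $x^{1/10}$.  When this
stops, all entries but at most one exceed $x^{1/20}$.  Hence $\rad(n)$ is a
product of at most $20$ coprime factors $a_i$, each of which is prime or at
most $x^{1/10}$.  Factor $\rad(n+h)=\prod b_j$ in the same way.  Because the
first two cases are excluded, $a_ib_j\le x^{1+\delta}$ for all $i,j$.

For $N\in\{n,n+h\}$ we have $M=\varphi(\rad(N))\,N/\rad(N)$.  Therefore
\[
 d_0=\gcd\Bigl(M_{>y},\ \prod_i\varphi(a_i),\ \prod_j\varphi(b_j)\Bigr)
 >x^{\eps-4\delta}\ge x^{\eps/2}.
\]
As $d_0$ divides $\prod_{i,j}\gcd(d_0,\varphi(a_i),\varphi(b_j))$, there are
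$a=a_i$ and $b=b_j$ whose totients have a common divisor
$d=d_{>y}>x^{\eps/800}$.  Also $(a,b)\le(n,h)\le x^\delta$.  For fixed $a,b$,
the conditions $a\mid n$ and $b\mid n+h$ leave at most
$x(a,b)/(ab)+1\le2x^{1+\delta}/(ab)$ values of $n$.  By
Lemma~\ref{lem:rough}, this case contributes at most
\[
 2x^{1+\delta}\sum_{\substack{d>x^{\eps/800}\\d=d_{>y}}}\mathfrak m(d)^2
 \le x^{1+\delta-\eps^2/3200+o(1)}=x^{1-\delta+o(1)}.
\]

\medskip\noindent\emph{The remaining primes.}
Now $M_{>y}\le x^\eps$.  If $n$ or $n+h$ lies outside $\cA$, it has a prime
factor $p>x^{3\eps}$.  Since $p-1\mid M$, we have $p-1=rs$ with $r\le x^\eps$,
$P^+(s)\le y$ and $s\ge x^{2\eps}/2$.  The number of such $n$ is at most
\[
 2x\sum_{r,s}\frac1{rs}
 \ll x^{1-\eps}\log x\prod_{p\le y}(1-p^{-1/2})^{-1}=x^{1-\eps+o(1)},
\]
because the product is $\exp\{O(\sqrt y)\}$.  Adding the four cases proves the
theorem.
\end{proof}

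\section{The estimate for all shifts}

Let $C_h$ be the number of $n>x^{1-2\eps}$ such that $(n,h)=1$ and
$n,n+h\in\cA$.  Apply Theorem~\ref{thm:transfer}, discard the $n$ with
$n\le x^{1-\eps}$ or $(n,h)>x^\eps$, and divide $n$ and $h$ by $(n,h)$.  This
gives
\begin{equation}\label{eq:reduction}
 \#\cE_h(x)\le L^{o(1)}\max_{h'\mid h}C_{h'}+O(x^{1-\eps^2/7000}).
\end{equation}
Since $L=x^{o(1)}$, every power saving is negligible, and it remains to bound
$C_h$.  Let $\one_N$ be the indicator function of
$\{m\in\cA:m\sim N,\ (m,h)=1\}$.

\begin{proposition}[Small conductors]\label{prop:small}
Let $F=\one_{N_1}*\cdots*\one_{N_k}$, where $k\le3$, all $N_i\ge1$,
$N_1\ge x^{4\eps}$ and $N_1\cdots N_k\le x$.  For $1\le Q\le x$,
\begin{equation}\label{eq:small}
 \sum_q\one_Q(q)F(-h;q)\le xL^{-1+O(\eps)}Q^{-\lambda}
 +\sum_{\substack{q\sim Q\\(q,h)=1}}|F^\flat(-h;q)|.
\end{equation}
\end{proposition}

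\begin{proof}
For $(m,q)=1$, summation over the primitive characters of each conductor $d$
gives
\[
 \Bigl|\sum_{\substack{\chi\bmod q\\\cond\chi\le x^\eps}}\chi(m)\Bigr|
 =\Bigl|\sum_{\substack{d\mid q\\d\le x^\eps}}\
   \sum_{e\mid(d,m-1)}\varphi(e)\mu(d/e)\Bigr|
 \le\tau(q)\sum_{\substack{e\mid(q,m-1)\\e\le x^\eps}}e.
\]
Hence
\[
 |F^\sharp(-h;q)|\le\frac{\tau(q)}{\varphi(q)}
 \sum_{\substack{e\mid q\\e\le x^\eps}}eF(-h;e)
 \le\frac{x^{1-\lambda}L^{O(\eps)}}q.
\]
Here we applied \eqref{eq:censusAP} to the first factor of $F$ and
\eqref{eq:census} to the others.  Summing over $q$ by \eqref{eq:census} proves
\eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\theta=\frac12$]
Let $n$ be counted by $C_h$.  By \eqref{eq:greedy}, we can write $n=m_1m_2$
and choose $q\mid n+h$ so that
\[
 m_1,m_2>x^{1/2-3\eps},\qquad x^{1/2-8\eps}<q\le x^{1/2-5\eps}.
\]
These three integers lie in $\cA$ and are coprime to $h$.  So $C_h$ is at most
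a sum of $O((\log x)^3)$ expressions \eqref{eq:small}, with $k=2$ and
$Q\le x^{-\eps}\min(N_1,N_2)$.  The first term on the right of
\eqref{eq:small} is $xL^{-3/2+O(\eps)}$.  Since
$\widehat F=\widehat\one_{N_1}\widehat\one_{N_2}$, Cauchy--Schwarz and
Lemma~\ref{lem:sieve} bound the second by $x^{1-\eps+o(1)}$.  Use
\eqref{eq:reduction} and let $\eps\to0$.
\end{proof}

\section{Cancellation in a determinant sum}

This section contains the only use of Theorem~\ref{thm:GM}.  The weight has
mean zero, which makes the main terms cancel without being evaluated.

\begin{proposition}[Determinant sums with a mean-zero weight]\label{prop:det}
Fix $\kappa>0$.  Let $A,N,R,V,Z\in[1,x^2]$, and let $\ell$ and $t\le Z$ be
positive integers.  Put
\[
 X=ARV,\qquad J=RV/N,\qquad B=R^2+\ell+J,
\]
and assume that
\begin{equation}\label{eq:dethyp}
 J\ge x^\kappa,\qquad 1\le N/A\le R^2,\qquad R^2B\le x^{-\kappa}X.
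\end{equation}
Let $\Phi(m,n,u)$ be real, smooth, and supported on $m\asymp AR$, $n\asymp N$,
$|u|\asymp V$.  Suppose that
\[
 \partial_m^i\partial_n^j\partial_u^k\Phi
 \ll_{i,j,k}\frac{Z^{i+j+k}}{(AR)^iN^jV^k},\qquad
 \int_\R\Phi(m,n,u)\,du=0\quad\text{for all }m,n.
\]
Let $|c(a,n)|\le1$ and $|\gamma_r|\le1$, with $\gamma_r=0$ unless $r\sim R$
and $(r,\ell)\le Z$.  Then, for an absolute constant $C$,
\[
 \mathcal T:=\sum_{a,n,r\ge1}c(a,n)\gamma_r
 \sum_{\substack{u,v\in\Z,\ u\equiv v\ (t)\\aru-nv=\ell}}\Phi(ar,n,u)
 \ll Z^CXx^{-\kappa/C}.
\]
\end{proposition}

\begin{proof}
Introduce the column vectors $z=(z_1,z_2)=(ru,v)$ and $w=(w_1,w_2)=(n,a)$.
The matrix $(z,w)$ has determinant $\ell$.  We have $X=JAN$ and $\ell=o(X)$,
so on the support of the sum
\begin{equation}\label{eq:box}
 |z_1|\asymp JN,\qquad |z_2|\asymp JA,\qquad w_1\asymp N,\qquad w_2\asymp A.
\end{equation}
The arithmetic conditions say that $z$ belongs to the lattice
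\[
 \Lambda_r=\{(ru,v):u,v\in\Z,\ u\equiv v\ (\mathrm{mod}\ t)\}\supseteq rt\Z^2.
\]

\medskip\noindent\emph{Cauchy--Schwarz.}
For a given $w$, the integer solutions $z$ of $\det(z,w)=\ell$ fall into at
most $\gcd(w_1,w_2)$ classes modulo $\Z w$.  So there are at most $ANx^{o(1)}$
pairs consisting of a vector $w$ and such a class.  Cauchy--Schwarz over these
pairs gives
\begin{equation}\label{eq:CS}
 |\mathcal T|^2\le x^{o(1)}AN\sum_{r,s}\gamma_r\overline{\gamma_s}
 \sum_{j\in\Z}\ \sum_{(z,w)\in\cN_j}F_j(z,w),
\end{equation}
where, suppressing the dependence on $r$ and $s$,
\begin{align*}
 \cN_j&=\{(z,w)\in M_2(\Z):\det(z,w)=\ell,\ z\in\Lambda_r,\ z+jw\in\Lambda_s\},\\
 F_j(z,w)&=\Phi\Bigl(rw_2,w_1,\frac{z_1}r\Bigr)
           \Phi\Bigl(sw_2,w_1,\frac{z_1+jw_1}s\Bigr).
\end{align*}
Only $|j|\ll J$ contribute.

\medskip\noindent\emph{Degenerate terms.}
Let $1\le G\le x$ be a parameter.  By the divisor bound, $j$ and the nonzero
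integer $z_1w_2\ll X$ determine $z,w,r,s$ in $x^{o(1)}$ ways.  Hence $j=0$
contributes at most $Xx^{o(1)}$ to the multiple sum in \eqref{eq:CS}.  For
$j\ne0$, the integer $(r,s)$ divides both $z_1w_2$ and $\det(z,z+jw)=j\ell$.
So the terms with $j\ne0$ and $(r,s)>G$ contribute at most $x^{o(1)}JX/G$.
From now on $(r,s)\le G$.

\medskip\noindent\emph{Orbits.}
Put $\Gamma^0(k)=\{g\in\SL_2(\Z):k\mid g_{12}\}$ and
\[
 \Gamma=\{g\in\Gamma^0(rst):g\equiv I\ (\mathrm{mod}\ t)\}.
\]
This congruence subgroup has index between $rs$ and $t^4rs\,x^{o(1)}$.  It
preserves $\Lambda_r$ and $\Lambda_s$, so it acts on $\cN_j$ from the left.

Suppose that $(z,w)$ and $(z',w')=g(z,w)$ both lie in $\cN_j$, where
$g\in\SL_2(\Z)$.  Then
\[
 \ell g_{12}=w_1'z_1-w_1z_1'=w_1'(z_1+jw_1)-w_1(z_1'+jw_1')
\]
is divisible by $r$ and by $s$.  Thus $g\in\Gamma^0(k)$, where
$k=[r,s]/([r,s],\ell)\ge rs/(GZ^2)$.  It follows that each
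$\SL_2(\Z)$-orbit contains at most $\nu$ of the $\Gamma$-orbits in $\cN_j$,
where $\nu=GZ^6x^{o(1)}$.  The $\SL_2(\Z)$-orbits of integer matrices of
determinant $\ell$ correspond, through their rows, to the $\sigma(\ell)$
sublattices of $\Z^2$ of index $\ell$.  Therefore
\begin{equation}\label{eq:density}
 \mathfrak c(j):=\frac{|\Gamma\backslash\cN_j|}{\vol(\Gamma\backslash\SL_2(\R))}
 \ll\frac{\nu\sigma(\ell)}{R^2}.
\end{equation}
We have $\cN_{j+st}=\cN_j$.  Also $(z,w)\mapsto(z+rtw,w)$ is a bijection from
$\cN_{j+rt}$ to $\cN_j$ that commutes with $\Gamma$.  Hence $\mathfrak c(j)$
has period $t\cdot(r,s)\le GZ$.

\medskip\noindent\emph{The counting theorem.}
Regard $F_j$ as a function on $\SL_2(\R)$ through $g=(z,w)/\sqrt\ell$, and
eliminate $w_1=(z_1w_2-\ell)/z_2$.  By \eqref{eq:box}, a smooth partition of
unity splits $F_j$ into $O(1)$ bounded multiples of functions admissible in
Theorem~\ref{thm:GM}, with derivative parameter $O(Z)$ and
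\[
 A_0D_0\asymp X/\ell,\qquad A_0/C_0\asymp N/A,\qquad D_0/C_0\asymp1/J.
\]
Take $X_1=R^2$, $X_2=B/\ell$ and $X_0\asymp X/(R^2B)\ge x^\kappa$.  With
$\mathcal I(j)=\int F_j\,dg$, we obtain
\begin{equation}\label{eq:applied}
 \sum_{\cN_j}F_j=\mathfrak c(j)\mathcal I(j)
 +O\bigl(Z^{O(1)}x^{o(1)}(X/\ell)^{1/2}X_0^{1/4}(\cK_1\cK_2)^{1/2}\bigr),
\end{equation}
where each kernel is summed over the $O(1)$ pieces.

\medskip\noindent\emph{The main terms.}
Haar measure is proportional to $dg_{11}\,dg_{21}\,dg_{22}/|g_{21}|$, so the
region \eqref{eq:box} has measure $O(X/\ell)$.  As a function of a real
variable, $\mathcal I(j)$ is supported on $|j|\ll J$ and satisfies
$\mathcal I\ll X/\ell$ and $\mathcal I'\ll ZX/(\ell J)$.  The mean-zero
hypothesis gives $\int_\R F_j(z,w)\,dj=0$ for every $(z,w)$, and so
$\int_\R\mathcal I=0$.  By \eqref{eq:meanzero}, the sum of $\mathcal I(j)$
over the nonzero $j$ in any residue class is $O(ZX/\ell)$.  Now
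\eqref{eq:density} and periodicity give
\begin{equation}\label{eq:mainterms}
 \sum_{r,s}\Bigl|\gamma_r\gamma_s\sum_{j\ne0}\mathfrak c(j)\mathcal I(j)\Bigr|
 \le(GZ)^{O(1)}x^{o(1)}X.
\end{equation}

\medskip\noindent\emph{The first kernel.}
Let $1\le Y\ll R^2$, and count the $g\in\Gamma$ with $\|g\|_{N/A}\ll Y$.  If
$g_{12}g_{21}\ne0$, this product is a multiple of $rs$ of size $O(Y^2)$, and it
determines $g$ in $x^{o(1)}$ ways.  If $g_{12}g_{21}=0$, there are
$O(1+YN/(AR^2)+YA/N)=O(Y)$ choices, by \eqref{eq:dethyp}.  The total is at
most $x^{o(1)}Y$.  Dyadic summation gives $\cK_1\le x^{o(1)}$.

\medskip\noindent\emph{The second kernel.}
Fix $j\ne0$.  We claim that
\begin{equation}\label{eq:K2}
 \sum_{r,s}|\gamma_r\gamma_s|\,\cK_2\le\nu x^{o(1)}\ell B.
\end{equation}
For $(z,w),(z',w')\in\cN_j$, the matrix $\xi=\ell(z,w)^{-1}(z',w')$ is integral
and has determinant $\ell^2$.  Moreover,
\[
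 r\mid\xi_{21}=\det(z,z'),\qquad
 s\mid P(\xi):=\xi_{21}+j(\xi_{22}-\xi_{11})-j^2\xi_{12}
   =\det(z+jw,z'+jw').
\]
Write $\xi=e\eta$ with $\eta$ primitive.  Then $\ell=em$ for an integer $m$,
and $\det\eta=m^2$.  The rows of $(z,w)$ lie in the lattice
$\{b\in\Z^2:b\eta\equiv0\ (\mathrm{mod}\ m)\}$, which has index $m$ by the
Smith normal form.  They span a sublattice of index $e$ in it.  Hence each
$\xi$ occurs at most $\nu\sigma(e)$ times in $\cK_2$.

Fix $e\mid\ell$ and $1\le Y\ll X_2$.  The condition
$\|\xi/\ell\|_{1/J}\ll Y$ says that
\[
 \eta_{11},\eta_{22}\ll Ym,\qquad \eta_{12}\ll Ym/J,\qquad \eta_{21}\ll YmJ.
\]
The following counts hold up to factors $x^{o(1)}$.
\begin{itemize}
\item There are at most $(Ym)^2+YmJ$ such matrices $\eta$.  If
$\eta_{12}\eta_{21}\ne0$, choose the diagonal and use the divisor bound.
Otherwise the diagonal entries divide $m^2$.
\item At most $Ym$ of them have $\eta_{21}=0$.  At most $Ym$ have $P(\eta)=0$,
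because conjugation by
$\left(\begin{smallmatrix}1&0\\j&1\end{smallmatrix}\right)$ fixes $\eta_{12}$
and replaces $\eta_{21}$ by $P(\eta)$.
\item At most one has $\eta_{21}=P(\eta)=0$, because the diagonal then
determines $\eta_{12}$.
\end{itemize}
Given $\xi$, there are $x^{o(1)}$ choices of $r$ if $\xi_{21}\ne0$, and $O(R)$
choices otherwise.  The same holds for $s$ and $P(\xi)$.  So the terms with
this $e$ and with norm $\asymp Y$ contribute at most
\[
 \nu x^{o(1)}\frac eY\bigl((Ym)^2+YmJ+RYm+R^2\bigr)
 \le\nu x^{o(1)}\ell\,(Y\ell+J+R^2).
\]
Since $Y\ell\ll B$, summing over $e$ and dyadic $Y$ proves \eqref{eq:K2}.

\medskip\noindent\emph{Conclusion.}
By \eqref{eq:K2} and Cauchy--Schwarz in $r,s$, the errors in
\eqref{eq:applied} for one value of $j\ne0$ sum to at most
\[
 (GZ)^{O(1)}x^{o(1)}X_0^{1/4}(XR^2B)^{1/2}\le(GZ)^{O(1)}x^{o(1)}XX_0^{-1/4}.
\]
Insert this, \eqref{eq:mainterms} and the degenerate terms in \eqref{eq:CS}.
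Since $ANJ=X$ and $J,X_0\gg x^\kappa$,
\[
 |\mathcal T|^2\le x^{o(1)}X^2\bigl(G^{-1}+(GZ)^{C_1}x^{-\kappa/4}\bigr)
\]
for an absolute constant $C_1$.  Choose $G=x^{\kappa/(4C_1+4)}$.
\end{proof}

\section{Moduli beyond the square root}

\begin{proposition}[Triple convolutions]\label{prop:triple}
Fix $\kappa>0$, and let $\eps$ be sufficiently small in terms of $\kappa$.
Suppose that $U,A,R,Q\ge1$ satisfy $UAR\le x$ and
\begin{equation}\label{eq:triplehyp}
 U\ge x^\kappa A,\qquad R\ge x^\kappa,\qquad
 x^\eps\le\frac{AR}Q\le x^{12\eps},\qquad R^2(R^2+h)\le x^{-\kappa}UAR.
\end{equation}
Let $\alpha,\beta,\gamma$ be real sequences bounded by $1$ in absolute value.
Assume that they are supported on integers coprime to $h$ in $(U,2U]$,
$(A,2A]$ and $(R,2R]$ respectively.  Then
\[
 \Sigma:=\sum_{\substack{q\sim Q\\(q,h)=1}}
 |(\alpha*\beta*\gamma)^\flat(-h;q)|\le x^{1-\eps/2+o(1)}.
\]
\end{proposition}

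\begin{proof}
Put $f=\beta*\gamma$, $D=AR$ and $T=D/Q$.  Fix a smooth $W\ge0$ that is
supported on $[\frac12,5]$ and equals $1$ on $[1,4]$.  Define
\[
 \cV_\phi(Y)=\sum_qW\Bigl(\frac qQ\Bigr)
 \sum_{\substack{b\bmod q\\(b,q)=1}}|f^\flat(b;q)|^2
 \sum_{u:\ q\mid ub+h}\phi\Bigl(\frac uY\Bigr).
\]
We have $(\alpha*f)^\flat(-h;q)=\sum_{(u,q)=1}\alpha_uf^\flat(-h\overline u;q)$,
where $\overline u$ is the inverse of $u$ modulo $q$.  Cauchy--Schwarz
therefore gives $\Sigma^2\ll UQ\,\cV_W(U)$.

For $Y\ge Q$ the sum over $u$ is $O(Y/Q)$, so Lemma~\ref{lem:sieve} gives
$\cV_W(Y)/Y\le x^{-\eps+o(1)}D^2/Q$.  The function
$W_0(\xi)=W(\xi)-\frac12W(\xi/2)$ has integral zero, and
\[
 \frac{\cV_W(Y)}Y=\frac{\cV_W(2Y)}{2Y}+\frac{\cV_{W_0}(Y)}Y.
\]
We shall prove that
\begin{equation}\label{eq:target}
 |\cV_{W_0}(Y)|\le x^{o(1)}YD\qquad(U\le Y\le Q).
\end{equation}
Since $D\le x^{-\eps}D^2/Q$, repeated doubling then gives
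$\cV_W(U)\le x^{-\eps+o(1)}UD^2/Q$.  Thus $\Sigma^2\le x^{2-\eps+o(1)}$, as
required.

The numbers $f(b;q)$ and $f^\sharp(b;q)$ are real.  To prove
\eqref{eq:target}, expand $(f^\flat)^2=f^2-2ff^\sharp+(f^\sharp)^2$.  In the
first two terms the condition $(b,q)=1$ is automatic, because $q\mid ud+h$ and
$(d,h)=1$ imply $(d,q)=1$.

\medskip\noindent\emph{The term $f^2$.}
This is
\[
 \sum_qW\Bigl(\frac qQ\Bigr)\sum_{d\equiv d'\ (q)}f(d)f(d')
 \sum_{u:\ q\mid ud+h}W_0\Bigl(\frac uY\Bigr).
\]
The part with $d=d'$ is at most $x^{o(1)}YD$ by the divisor bound.  By
symmetry it remains to treat $d-d'=tq$ with $1\le t\le6T$.  The integers
$v=(ud+h)/q$ and $v'=(ud'+h)/q$ satisfy
\[
 dv'-d'v=th,\qquad v\equiv v'\pmod t.
\]
Conversely, given $d-d'=tq$, each solution of these two conditions arises from
the unique integer $u=(v-v')/t$.

Write $d=ar$ and $d'=n$, and fix $t$ and the class of $r$ modulo $t$.  The
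condition $t\mid ar-n$ then involves only $a$ and $n$, and we absorb it in
$c(a,n)$ along with $\beta_af(n)$.  Up to a factor $x^{o(1)}$, we obtain a sum
as in Proposition~\ref{prop:det}, with $N=D$, $V=YT$, $\ell=th$, $Z=6T$ and
\[
 \Phi(m,n,v')=W\Bigl(\frac mD\Bigr)W\Bigl(\frac nD\Bigr)
 W\Bigl(\frac{m-n}{tQ}\Bigr)W_0\Bigl(\frac{(m-n)v'-th}{tnY}\Bigr).
\]
This weight has integral zero in $v'$.  It is supported on $v'\asymp YT$
because $h\le YD$, and each normalized derivative costs $O(T)$.  Also
$(r,\ell)\le t$.  Finally,
\[
 X=YDT,\qquad N/A=R,\qquad x^\kappa\le J=YT/A\le R,
\]
so \eqref{eq:triplehyp} gives \eqref{eq:dethyp} with $\kappa/2$ in place of
$\kappa$.  The $O(T^2)$ choices of $t$ and of the class contribute at most
$x^{O(\eps)-\kappa/(2C)}YD$ in total.  This is acceptable when $\eps$ is small.

\medskip\noindent\emph{The term $ff^\sharp$.}
For $(d,q)=1$ we can write
$f^\sharp(d;q)=\sum_\chi c_\chi(q)\overline\chi(d)$.  Here $\chi$ runs over the
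at most $x^{2\eps}$ primitive characters of conductor at most $x^\eps$, and
$|c_\chi(q)|\le x^{o(1)}T$.  Fix $\chi$, and write $uar+h=qv$ as
$ar(-u)-q(-v)=h$.  Apply Proposition~\ref{prop:det} with $N=Q$, $V=Y$,
$\ell=h$, $t=Z=1$ and
\[
 \Phi(m,n,u)=W(m/D)\,W(n/Q)\,W_0(-u/Y).
\]
Now $X=YD$, $N/A=R/T\ge1$ and $J=YT/A$, so \eqref{eq:dethyp} again holds with
$\kappa/2$.  The total is again at most $x^{O(\eps)-\kappa/(2C)}YD$.

\medskip\noindent\emph{The term $(f^\sharp)^2$.}
For each $q$, the function $b\mapsto f^\sharp(b;q)^2$ is a combination of at
most $x^{4\eps}$ characters $\psi$ modulo $q$.  Their conductors are at most
$x^{2\eps}$ and their coefficients are at most $x^{o(1)}T^2$.  Put $e=(q,h)$.
The conditions $q\mid ub+h$ and $(b,q)=1$ force $u=eu_1$ with $(u_1,q/e)=1$,
and they fix $b$ modulo $q/e$.  The sum of $\psi(b)$ over these $b$ vanishes
unless $\psi$ is induced by a character $\psi_1$ modulo $q/e$.  In that case
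\[
 \Bigl|\sum_{b\bmod q}\psi(b)\sum_{u:\ q\mid ub+h}W_0\Bigl(\frac uY\Bigr)\Bigr|
 \le e\,\Bigl|\sum_{u_1}\overline{\psi_1}(u_1)W_0\Bigl(\frac{eu_1}Y\Bigr)\Bigr|
 \ll e\,\tau(q)x^{2\eps}.
\]
For the last step, pass to the primitive character by M\"obius inversion and
apply \eqref{eq:meanzero} in each class modulo its conductor.  Since
$\sum_{q\le5Q}(q,h)\le5Q\tau(h)$, this term is at most $x^{O(\eps)}Q\le YD$.
This proves \eqref{eq:target}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\theta>\frac12$]
Fix $0<\kappa<(2\theta-1)/10$, and take $\eps$ small in terms of $\kappa$.  Let
$h\le x^{3-4\theta}$, and let $n$ be counted by $C_h$.  By \eqref{eq:greedy},
we can write $n=uar$ and choose $q\mid n+h$ so that each of
\[
 \frac a{x^{1-\theta+\kappa}},\qquad
 \frac r{x^{2\theta-1-4\kappa}},\qquad
 \frac q{x^{\theta-3\kappa-5\eps}}
\]
lies in $(1,x^{3\eps}]$.  Then $u>x^{1-\theta+3\kappa-8\eps}$.  So $C_h$ is at
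most a sum of $O((\log x)^4)$ expressions \eqref{eq:small}, with
$F=\one_U*\one_A*\one_R$ and $x^{1-2\eps}/8\le UAR\le x$.

The first three conditions in \eqref{eq:triplehyp} follow from these ranges.
The fourth holds because $\theta\le\frac58$ and $h\le x^{3-4\theta}$ give
\[
 R^4\le x^{1-16\kappa+12\eps},\qquad R^2h\le x^{1-8\kappa+6\eps}.
\]
Propositions~\ref{prop:small} and~\ref{prop:triple} now yield
$C_h\le xL^{-1-\theta+3\kappa+O(\eps)}$.  Use \eqref{eq:reduction}, and let
$\eps$ and $\kappa$ tend to zero.
\end{proof}

\section{Averaging over the shift}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Take $\eps\le\kappa/4$.  By Theorem~\ref{thm:transfer}, it suffices to show
that at most $HxL^{-2+O(\eps)}$ pairs $n,n'\in\cA\cap(x^{1-\eps},x]$ satisfy
$|n-n'|\le H$.

By \eqref{eq:greedy}, each such $n$ is a product $m_1m_2$ with
$x^\eps<m_1\le x^{4\eps}$ and $m_2\in\cA$.  There are $O((\log x)^2)$ dyadic
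ranges $m_i\sim M_i$ to consider, and they satisfy
\[
 x^\eps/2\le M_1\le H,\qquad M_2\gg x^{1-5\eps},\qquad M_1M_2\le x.
\]
For each of them put
\[
 F_1(t)=\sum_{m\sim M_1}m^{it},\qquad
 F_2(t)=\sum_{m\sim M_2,\ m\in\cA}m^{it},\qquad
 F_1(t)F_2(t)=\sum_nw(n)n^{it}.
\]
Cut the line into intervals of length $H$ and apply Cauchy--Schwarz.  This
bounds the number of pairs by $O((\log x)^4)$ times the largest of the sums
$\sum_{|n-n'|\le H}w(n)w(n')$.

Let $T=M_1M_2/H$, so that $T\le M_2$.  The pairs in the last sum satisfy
$|\log(n/n')|\le1/T$.  Positivity of the Fej\'er kernel therefore gives
\[
 \sum_{|n-n'|\le H}w(n)w(n')\ll\frac1T\int_{-T}^T|F_1(t)F_2(t)|^2\,dt.
\]
Since $M_1\ge x^\eps/2$, van der Corput's estimates \cite[Chapter~8]{IK} give
$c=c(\eps)>0$ such that
\[
 F_1(t)\ll\frac{M_1}{1+|t|}+M_1^{1-c}\qquad(|t|\le x).
\]
With the first term we use $|F_2(t)|\ll M_2^{1-\lambda}L^{4\eps}$, from
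\eqref{eq:census}.  With the second we use the mean value theorem
$\int_{-T}^T|F_2|^2\ll(T+M_2)M_2$ \cite[Theorem~9.1]{IK}.  The result is
\[
 \sum_{|n-n'|\le H}w(n)w(n')
 \ll HM_1M_2\bigl(M_2^{-2\lambda}L^{8\eps}+M_1^{-2c}\bigr)
 \le HxL^{-2+O(\eps)}.
\]
Let $\eps\to0$.  The last assertion of the theorem follows from Markov's
inequality.
\end{proof}

\section{Sharpness and further consequences}\label{sec:further}

\begin{proposition}[A lower bound from popular values]\label{prop:lower}
Let $N^*=N^*(x)=\max_M\#\{n\le x:\varphi(n)=M\}$.  For $1\le H\le x$,
\[
 \sum_{h\le H}E_h(x)\ge\frac{H(N^*)^2}{4x}-N^*L^{o(1)}.
\]
\end{proposition}

\begin{proof}
Choose $M$ attaining the maximum, and cover $(0,x]$ by at most $2x/H$ disjoint
intervals of length $H$.  By Cauchy--Schwarz, at least $H(N^*)^2/(4x)-N^*/2$
pairs $n<n+h$ of preimages of $M$ lie in a common interval.  If such a pair has
the form \eqref{eq:diagonal}, then $p\mid n$ and $q-1\mid M$.  The integers
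$n,p,q$ determine $j=n/p$ and $j+h=j(p-1)/(q-1)$.  So each $n$ is diagonal for
at most $\tau(n)\tau(M)=L^{o(1)}$ shifts.
\end{proof}

\begin{remark}[Optimality]
Pomerance \cite{Pom80} proved that $N^*\le xL^{-1+o(1)}$, and derived equality
from a conjecture on smooth shifted primes.  If equality holds, then
Theorem~\ref{thm:mean} and Proposition~\ref{prop:lower} give
\[
 \frac1H\sum_{h\le H}E_h(x)=xL^{-2+o(1)}\qquad(x^\kappa\le H\le x).
\]
The preprint \cite{OpenAI} shows that, for each $\eps>0$, infinitely many $M$
have more than $M^{1-\eps}$ preimages.  Together with
Proposition~\ref{prop:lower}, this rules out any bound $E_h(x)\ll x^{1-c}$ with
$c>0$ that is uniform for $h\le x^\kappa$.
\end{remark}

\begin{remark}[The truncated diagonal]\label{rem:cutoff}
The theorems of \cite{Li} subtract only the number $D_{h,>Y}(x)$ of diagonal
$n\le x$ with $P^+(\varphi(n))>Y$.  Their cutoffs satisfy
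$h\le Y\le\exp\{\frac12\sqrt{\log x\,\log_2x}\}$.  For an omitted diagonal
solution, the integers $j$ and $r$ in \eqref{eq:GHP} satisfy $\rad(j)\mid h$,
$r\mid\varphi(n)$ and $jr\le x$.  By the Rankin bound \cite[Lemma~2.5]{Li},
\[
 0\le D_h(x)-D_{h,>Y}(x)\le\sum_{\substack{m\le x\\P^+(m)\le Y}}\tau(m)
 \le x\exp\{-(1-o(1))\sqrt{\log x\,\log_2x}\}.
\]
Thus Theorem~\ref{thm:main} implies both the fixed-rank and the moving-rank
decomposition of \cite{Li}.
\end{remark}

\end{document}
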